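\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cW}{{\mathcal W}}
\newcommand{\Fb}{{\mathbb F}}
\newcommand{\Nb}{{\mathbb N}}
\newcommand{\Rb}{{\mathbb R}}
\newcommand{\Tb}{{\mathbb T}}
\newcommand{\Zb}{{\mathbb Z}}
\newcommand{\Map}{{\rm Map}}
\newcommand{\Sym}{{\rm Sym}}
\newcommand{\coker}{{\rm coker}}
\newcommand{\diag}{{\rm diag}}
\newcommand{\rk}{{\rm rk}}
\newcommand{\halg}{h_{\rm alg}}
\newcommand{\eps}{\varepsilon}

\allowdisplaybreaks

\begin{document}

\title{Bivariant entropy of algebraic actions}
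\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Yuzvinsky's addition formula for entropy fails for every nonamenable sofic group. We show that it holds for all sofic groups, and all their actions by automorphisms of compact metrizable groups, once the entropy of the quotient is measured relative to the extension. We also extend Peters' formula, which computes the entropy of an algebraic action by counting in the dual module, to all sofic groups and all countable modules.

For an arbitrary countable group $\Gamma$, we show that the logarithm of the Fuglede-Kadison determinant extends to a function with the formal properties of entropy, on finitely presented $\Zb\Gamma$-modules of rank zero, exactly when L\"uck's determinant conjecture holds for nonsingular matrices over $\Zb\Gamma$.
\end{abstract}

\maketitle

\section{Introduction} \label{S-introduction}

For a countable group $\Gamma$, an algebraic action is an action of $\Gamma$ by automorphisms of a compact metrizable abelian group. Every such group is the Pontryagin dual $\widehat{\cM}$ of a countable $\Zb\Gamma$-module $\cM$, so the entropy of the action is a numerical invariant of $\cM$.

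When $\Gamma$ is amenable, the study of this invariant rests on three theorems. The first is the addition formula
\begin{align} \label{E-classical}
h(X)=h(X/K)+h(K)
\end{align}
for a closed invariant normal subgroup $K$ of a compact group $X$. It is due to Yuzvinsky for $\Zb$ \cite{Yuzvinsky}, to Lind, Schmidt and Ward for $\Zb^d$ \cite{LSW}, and to Li in general \cite{Li12}. The second is Peters' formula, which expresses $h(\widehat{\cM})$ as a growth rate of finite subsets of $\cM$ \cite{Peters, LT}. The third identifies the entropy of the module presented by a nonsingular matrix with the logarithm of its Fuglede-Kadison determinant \cite{LT}.

Entropy was extended to actions of sofic groups by L.~Bowen \cite{Bowen10} and by Kerr and Li \cite{KL11, KL13}, and Hayes proved the third theorem in this generality \cite{Hayes16}. The first does not survive. The example of Ornstein and Weiss violates \eqref{E-classical} for free groups, and a theorem of Bartholdi gives counterexamples for all nonamenable sofic groups (Example~\ref{E-nonamenable}). See \cite[Section 3.4.4]{Bowen20} for a survey, and \cite{GS} for the relation between this failure and $L^2$-Betti numbers.

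The same difficulty occurs for Sylvester rank functions, and there it has been resolved. Li and Liang constructed a mean length for pairs of modules $\cM_1\subseteq \cM_2$ over the group ring of a sofic group \cite{LL19}. Li then showed that every Sylvester rank function on every ring extends to a function of pairs satisfying
$$\dim(\cM_2|\cM_3)=\dim(\cM_1|\cM_3)+\dim(\cM_2/\cM_1|\cM_3/\cM_1)$$
\cite[Theorems 3.3 and 3.4]{Li21}. For modules over $\Fb_p\Gamma$, mean length is related to entropy by a version of Peters' formula due to Liang \cite{Liang}. These methods use lengths of quotient modules. They do not see the entropy of connected groups, and they do not apply to nonabelian ones.

In this article we establish the first two theorems for all sofic groups. Let $h(Z|X)$ be the entropy of a factor $Z$ relative to its extension $X$, as introduced in \cite{LL19}. We prove that
\begin{align} \label{E-main}
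h(X)=h(X/K|X)+h(K)
\end{align}
for every action of a sofic group by automorphisms of a compact metrizable group $X$, and every closed invariant subgroup $K$. No assumption of commutativity, normality, expansiveness or finite entropy is needed. More generally, $X$ may be any compact space on which $K$ acts freely and compatibly with $\Gamma$ (Theorem~\ref{T-addition}). In particular, \eqref{E-classical} always holds as the inequality $h(X)\le h(X/K)+h(K)$. We also prove Peters' formula for every pair of countable $\Zb\Gamma$-modules (Theorem~\ref{T-Peters}). The point there is to count modulo \emph{bounded} combinations of the relations used in \cite{LL19}, instead of modulo the subgroup which they generate.

Together with Hayes' theorem, \eqref{E-main} shows that entropy satisfies the axioms of a Sylvester module rank function on finitely presented modules of rank zero, with the normalization given by determinants. These axioms make sense for every group. We prove that such a function exists if and only if every nonsingular matrix over $\Zb\Gamma$ has Fuglede-Kadison determinant at least $1$ (Theorem~\ref{T-determinant}). Thus this case of L\"uck's determinant conjecture is the only obstruction, and it produces Sylvester rank functions in every positive characteristic (Corollary~\ref{C-rank}).

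We work with topological entropy along an ultrafilter, as in \cite{LL19}. We make no claim about the entropy of Haar measure, or about independence of the sofic approximation. Theorem~\ref{T-determinant} asserts existence only, and it does not verify the determinant conjecture for any new group.

Section~\ref{S-entropy} fixes the definitions. The addition formula and its first consequences are proved in Section~\ref{S-addition}, and Peters' formula in Section~\ref{S-Peters}. Section~\ref{S-determinant} treats arbitrary groups.

All modules are left modules, and matrices act on row vectors from the right. We write $[d]=\{1, \dots, d\}$. A \emph{$\Gamma$-space} is a nonempty compact metrizable space on which $\Gamma$ acts by homeomorphisms. A \emph{$\Gamma$-group} is a compact metrizable group on which $\Gamma$ acts by continuous automorphisms.

\section{Sofic Entropy} \label{S-entropy}

Until Section~\ref{S-determinant}, $\Gamma$ is a countable sofic group. We fix a sofic approximation, that is, maps $\sigma_i: \Gamma\rightarrow \Sym(d_i)$ for $i\in \Nb$ with $d_i\to \infty$ and the following two properties. For all $s, t\in \Gamma$, the proportion of $v\in [d_i]$ with $\sigma_{i, s}\sigma_{i, t}(v)=\sigma_{i, st}(v)$ tends to $1$. For $s\neq t$, the proportion with $\sigma_{i, s}(v)=\sigma_{i, t}(v)$ tends to $0$. We also fix a free ultrafilter $\omega$ on $\Nb$.

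For a function $u$ on a set $T$ and $t\in T^d$, put $\bar{u}(t)=\frac{1}{d}\sum_{v\in [d]}u(t_v)$. All our continuity estimates come from the next lemma. It will mostly be applied to a constant sequence $u_n=u$.

\begin{lemma} \label{L-average}
Let $u_1\le u_2\le \cdots$ and $w$ be nonnegative continuous functions on a compact space $T$. Suppose that $w$ vanishes wherever all the $u_n$ vanish. For every $\eps>0$ there are $n\in \Nb$ and $\eta>0$ such that, for all $d\in \Nb$ and $t\in T^d$, $\bar{u}_n(t)\le \eta$ implies $\bar{w}(t)\le \eps$.
\end{lemma}
\begin{proof}
Some $u_n$ is positive on the compact set $\{w\ge \eps/2\}$. Thus $w\le \eps/2+Cu_n$ for some $C>0$. Take $\eta=\eps/(2C)$.
\end{proof}

Let $X$ be a $\Gamma$-space with a compatible metric $\rho$. For a nonempty finite set $F\subseteq \Gamma$, $\delta>0$ and $\sigma: \Gamma\rightarrow \Sym(d)$, put
$$\Map(X, F, \delta, \sigma)=\{\varphi\in X^d: \bar{\rho}(\varphi\sigma_s, s\varphi)\le \delta \mbox{ for all } s\in F\}.$$
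Let $a$ be a continuous pseudometric on $X$. A subset of $X^d$ is \emph{$(a, \eps)$-separated} if $\bar{a}(\varphi, \psi)>\eps$ for all its distinct elements $\varphi, \psi$. For $S\subseteq X^d$, denote by $N_\eps(S, a)$ the largest cardinality of an $(a, \eps)$-separated subset of $S$. Put
$$h_\eps(X, a)=\inf_{F, \delta}\lim_{i\to \omega}\frac{1}{d_i}\log N_\eps(\Map(X, F, \delta, \sigma_i), a), \qquad h(X, a)=\sup_{\eps>0}h_\eps(X, a).$$
By Lemma~\ref{L-average} these numbers do not depend on $\rho$. Either they are $-\infty$ for all $a$ and $\eps$, or every $h_\eps(X, a)$ is finite and nonnegative. The latter holds when $X$ has a fixed point, and in particular for $\Gamma$-groups. We use the convention $-\infty+\infty=-\infty$.

\begin{lemma} \label{L-pseudometric}
For continuous pseudometrics on $X$, the following hold.
\begin{enumerate}
\item If $a_1\le a_2\le \cdots$ and $b$ vanishes wherever all the $a_n$ vanish, then $h(X, b)\le \sup_nh(X, a_n)$.
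\item $h(X, a+b)\le h(X, a)+h(X, b)$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1). Given $\eps$, Lemma~\ref{L-average} provides $n$ and $\eta$ such that every $(b, \eps)$-separated set is $(a_n, \eta)$-separated.

(2). A set $S$ is covered by the closed $\eps$-balls around any maximal $\eps$-separated subset. Hence $N_{4\eps}(S, a+b)\le N_\eps(S, a)N_\eps(S, b)$. The claim follows, since the infimum over $(F, \delta)$ is a limit along a directed set.
\end{proof}

\begin{definition} \label{D-entropy}
Let $X\rightarrow Z$ be an equivariant continuous surjection of $\Gamma$-spaces, and let $a$ be the pull-back of a compatible metric on $Z$. The \emph{entropy of $Z$ relative to the extension $X$} is $h(Z|X):=h(X, a)$. We put $h(X):=h(X|X)$.
\end{definition}

By Lemma~\ref{L-pseudometric} the choice of metric does not matter, and $h(Z|X)\le h(X)$. By Lemma~\ref{L-average}, given $(F, \delta)$ there is a $\delta'>0$ such that $\Map(X, F, \delta', \sigma)$ maps into $\Map(Z, F, \delta, \sigma)$ for all $\sigma$. Thus also
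\begin{align} \label{E-outer}
h(Z|X)\le h(Z).
\end{align}

Let $\Tb=\Rb/\Zb$. For a countable $\Zb\Gamma$-module $\cM$, the dual $\widehat{\cM}={\rm Hom}(\cM, \Tb)$ is a $\Gamma$-group under $(sx)(m)=x(s^{-1}m)$. For $\cM_1\subseteq \cM_2$ we use the restriction map to define
$$h(\cM_1|\cM_2):=h(\widehat{\cM_1}|\widehat{\cM_2}), \qquad h(\cM):=h(\cM|\cM).$$

\begin{remark} \label{R-comparison}
In \cite{KL13, LL19} the sets $\Map$ are defined by quadratic means, and separation is measured in the supremum metric. This gives the same invariants. For the quadratic mean apply Lemma~\ref{L-average}. For separation, if $\bar{a}(\varphi, \psi)\le \eps\eta$ then $a(\varphi_v, \psi_v)\le \eps$ for all but $\eta d$ indices. So an $\bar{a}$-ball of radius $\eps\eta$ is covered by $e^{cd}$ balls of radius $\eps$ in the supremum pseudometric, where $c\to 0$ as $\eta\to 0$.

The entropy of Kerr and Li uses $\limsup$ in place of $\lim_{i\to \omega}$. By a diagonal argument over countably many $(\eps, F, \delta)$, for any countable family of actions our entropies agree with theirs along a suitable subsequence of $(\sigma_i)$. Thus formulas known for all sofic approximations apply here.
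\end{remark}

\begin{example} \label{E-nonamenable}
Suppose that $\Gamma$ is nonamenable, and let $p$ be a prime. By \cite{Bartholdi}, for some $n$ the module $\cM_2=(\Fb_p\Gamma)^n$ has a submodule $\cM_1\cong (\Fb_p\Gamma)^{n+1}$. The duals are full shifts, so $h(\cM_1)=(n+1)\log p>n\log p=h(\cM_2)$. Thus \eqref{E-classical} fails.
\end{example}

\section{The Addition Formula} \label{S-addition}

Let $K$ be a $\Gamma$-group. Let $X$ be a $\Gamma$-space with a continuous free right action of $K$ such that
$$s(xk)=(sx)(sk)\qquad (s\in \Gamma,\ x\in X,\ k\in K).$$
Let $L$ be a closed invariant subgroup of $K$. Then $X/K$, $X/L$ and $K/L$ are $\Gamma$-spaces. In this section we prove the following result.

\begin{theorem} \label{T-addition}
One has $h(X/L|X)=h(X/K|X)+h(K/L|K)$.
\end{theorem}

This setting, with $L$ trivial, is that of R.~Bowen's addition formula for a single transformation \cite{Bowen71} and of \cite[Theorem 6.1]{Li12}. As in those works, we compare the fibres with $K$ by translation.

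Fix compatible metrics $\rho$ on $X$ and $\kappa$ on $K$. Let $a$ and $b$ be the pseudometrics on $X$ pulled back from compatible metrics on $X/K$ and $X/L$ respectively. Let $c$ be the pseudometric on $K$ pulled back from one on $K/L$. For $\varphi\in X^d$ and $\psi\in K^d$, write $\varphi\psi\in X^d$ for the coordinatewise product. If $h(X)=-\infty$, then both sides in Theorem~\ref{T-addition} are $-\infty$, so we assume $h(X)\ge 0$.

\begin{lemma} \label{L-lower}
One has $h(X, b)\ge h(X, a)+h(K, c)$.
\end{lemma}
\begin{proof}
Let $\eps>0$. If $b(x, x')=0$, then $a(x, x')=0$. If $b(xk, xk')=0$, then $c(k, k')=0$, because $K$ acts freely. By Lemma~\ref{L-average} there is an $\eta>0$ such that, for all $d$, all $\chi, \chi', \varphi\in X^d$ and all $\psi, \psi'\in K^d$,
\begin{align}
\bar{b}(\chi, \chi')\le \eta &\ \Longrightarrow\ \bar{a}(\chi, \chi')\le \eps, \label{E-lower1}\\
\bar{b}(\varphi\psi, \varphi\psi')\le \eta &\ \Longrightarrow\ \bar{c}(\psi, \psi')\le \eps. \label{E-lower2}
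\end{align}

Let $(F, \delta)$ be given. For each $s\in F$, the function $\rho(x'k', s(xk))$ vanishes wherever $\rho(x', sx)+\kappa(k', sk)$ does. By Lemma~\ref{L-average} there is a $\delta'>0$ such that for every $\sigma$,
$$\Map(X, F, \delta', \sigma)\cdot \Map(K, F, \delta', \sigma)\subseteq \Map(X, F, \delta, \sigma).$$
Take an $(a, \eps)$-separated subset $E$ of the first factor and a $(c, \eps)$-separated subset $E'$ of the second. Let $\varphi, \varphi'\in E$ and $\psi, \psi'\in E'$ satisfy $\bar{b}(\varphi\psi, \varphi'\psi')\le \eta$. Since $\bar{a}(\varphi, \varphi')=\bar{a}(\varphi\psi, \varphi'\psi')$, from \eqref{E-lower1} we get $\varphi=\varphi'$. Then \eqref{E-lower2} gives $\psi=\psi'$. Therefore
$$N_\eta(\Map(X, F, \delta, \sigma), b)\ge |E|\cdot |E'|.$$
It follows that $h_\eta(X, b)\ge h_\eps(X, a)+h_\eps(K, c)$. Now let $\eps\to 0$.
\end{proof}

In the opposite direction the order of the choices matters. The scale at which we count in $K/L$ is chosen before $(F, \delta)$, and the scale at which we count in $X/K$ is chosen after it.

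\begin{lemma} \label{L-upper}
One has $h(X, b)\le h(X, a)+h(K, c)$.
\end{lemma}
\begin{proof}
Let $\eps>0$. We apply Lemma~\ref{L-average} three times.

First, $b(y, y')$ vanishes wherever $\rho(y, xk)+\rho(y', xk')+c(k, k')$ does. Thus there is an $\eps'>0$ such that
\begin{align} \label{E-upper1}
\bar{\rho}(\chi, \varphi\psi),\ \bar{\rho}(\chi', \varphi\psi'),\ \bar{c}(\psi, \psi')\le \eps' \ \Longrightarrow\ \bar{b}(\chi, \chi')\le \eps.
\end{align}

Second, let $(F, \delta)$ be given, and let $s\in F$. If
$$\rho(y, xk)+\rho(y', x'k')+\rho(x', sx)+\rho(y', sy)=0,$$
then $x'k'=s(xk)=x'(sk)$, and so $\kappa(k', sk)=0$ by freeness. We evaluate these two functions at $(x, y, k)=(\varphi_v, \chi_v, \psi_v)$, with $(x', y', k')$ the corresponding triple at $\sigma_s(v)$. Since $\sigma_s$ is a permutation, the first two summands have the same average. Hence there is a $0<\tau\le \eps'$ such that for every $\sigma$,
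\begin{align} \label{E-upper2}
\varphi, \chi\in \Map(X, F, \tau, \sigma),\ \ \bar{\rho}(\chi, \varphi\psi)\le \tau \ \Longrightarrow\ \psi\in \Map(K, F, \delta, \sigma).
\end{align}

Third, the continuous function $\min_{k\in K}\rho(y, xk)$ vanishes wherever $a(x, y)$ does. Thus there is an $\eta>0$ such that
\begin{align} \label{E-upper3}
\bar{a}(\varphi, \chi)\le \eta \ \Longrightarrow\ \bar{\rho}(\chi, \varphi\psi)\le \tau \mbox{ for some } \psi\in K^d.
\end{align}

Now take any finite $F'\supseteq F$ and $0<\tau'\le \tau$, and put $S=\Map(X, F', \tau', \sigma)$. Let $E$ be a maximal $(a, \eta)$-separated subset of $S$, and let $D$ be a $(b, \eps)$-separated subset of $S$. For each $\chi\in D$, use maximality and \eqref{E-upper3} to choose $\varphi_\chi\in E$ and $\psi_\chi\in K^d$ with $\bar{\rho}(\chi, \varphi_\chi\psi_\chi)\le \tau$. By \eqref{E-upper2} we have $\psi_\chi\in \Map(K, F, \delta, \sigma)$. If $\chi\neq \chi'$ and $\varphi_\chi=\varphi_{\chi'}$, then $\bar{c}(\psi_\chi, \psi_{\chi'})>\eps'$ by \eqref{E-upper1}. Therefore
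\begin{align} \label{E-upper4}
N_\eps(S, b)\le N_\eta(S, a)\cdot N_{\eps'}(\Map(K, F, \delta, \sigma), c).
\end{align}
Taking the limit along $\omega$ and the infimum over $(F', \tau')$, we obtain
$$h_\eps(X, b)\le h(X, a)+\lim_{i\to \omega}\frac{1}{d_i}\log N_{\eps'}(\Map(K, F, \delta, \sigma_i), c).$$
Since $\eps'$ does not depend on $(F, \delta)$, we get $h_\eps(X, b)\le h(X, a)+h_{\eps'}(K, c)$. The lemma follows.
\end{proof}

Lemmas~\ref{L-lower} and \ref{L-upper} prove Theorem~\ref{T-addition}. Letting a subgroup act by right translations and using \eqref{E-outer}, we obtain the following.

\begin{corollary} \label{C-group}
For any $\Gamma$-group $X$ and closed invariant subgroup $K$, one has
$$h(X)=h(X/K|X)+h(K)\le h(X/K)+h(K).$$
\end{corollary}

The estimate \eqref{E-upper4} holds for each $\sigma$ separately. Hence the inequality $h(X)\le h(X/K)+h(K)$ is also valid when entropy is defined with $\limsup$.

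\begin{corollary} \label{C-module}
For any countable $\Zb\Gamma$-modules $\cM_1\subseteq \cM_2\subseteq \cM_3$, one has
$$h(\cM_2|\cM_3)=h(\cM_1|\cM_3)+h(\cM_2/\cM_1|\cM_3/\cM_1).$$
\end{corollary}
\begin{proof}
Take $X=\widehat{\cM_3}$, and let $K$ and $L$ be the annihilators of $\cM_1$ and $\cM_2$. Then $X/L$, $X/K$, $K$ and $K/L$ are the duals of $\cM_2$, $\cM_1$, $\cM_3/\cM_1$ and $\cM_2/\cM_1$ respectively.
\end{proof}

\begin{corollary} \label{C-continuity}
Let $K_1\supseteq K_2\supseteq \cdots$ be closed invariant subgroups of a $\Gamma$-group $X$, with intersection $K$. Then $h(X/K_n|X)$ increases to $h(X/K|X)$. If $h(X)<+\infty$, then $h(K_n)$ decreases to $h(K)$.
\end{corollary}
\begin{proof}
Let $a_n$ be pulled back from a compatible metric on $X/K_n$. The pseudometric $a_1+\dots+a_n$ has the same zero set as $a_n$. So the first assertion follows from Lemma~\ref{L-pseudometric}(1). The second then follows from Corollary~\ref{C-group}.
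\end{proof}

The next consequence singles out the subgroup which carries the entropy. For amenable groups compare the IE group of Chung and Li \cite{CL}. For sofic groups, Hayes constructed a subgroup carrying the entropy by a different method, using convolution of measures \cite{Hayes21}.

\begin{corollary} \label{C-core}
Every $\Gamma$-group $X$ has a smallest closed invariant subgroup $X_0$ with $h(X/X_0|X)=0$. It has the following properties.
\begin{enumerate}
\item $h(X_0)=h(X)$, and $h(X_0/L|X_0)>0$ for every proper closed invariant subgroup $L$ of $X_0$.
\item If $h(X)<+\infty$, then a closed invariant subgroup $K$ satisfies $h(K)=h(X)$ if and only if $K\supseteq X_0$.
\item If $h(X)<+\infty$, then every injective continuous equivariant endomorphism $\theta$ of $X$ maps $X_0$ onto $X_0$.
\end{enumerate}
\end{corollary}
\begin{proof}
The family of closed invariant subgroups $K$ with $h(X/K|X)=0$ contains $X$. It is closed under finite intersections by Lemma~\ref{L-pseudometric}, and then under countable ones by Corollary~\ref{C-continuity}. As $X$ is second countable, the intersection $X_0$ of the whole family belongs to it.

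By Theorem~\ref{T-addition}, $h(X/L|X)=h(X_0/L|X_0)$ for all closed invariant $L\subseteq X_0$. This gives (1). Assertion (2) follows from Corollary~\ref{C-group}. For (3), the $\Gamma$-group $\theta(X_0)$ is isomorphic to $X_0$. By (2) it contains $X_0$, and it has no proper closed invariant subgroup of entropy $h(X)$. Thus it equals $X_0$.
\end{proof}

\section{Peters' Formula} \label{S-Peters}

Let $\cM_1\subseteq \cM_2$ be countable $\Zb\Gamma$-modules. For $v\in [d]$ and $b\in \cM_2$, let $\delta_vb\in \cM_2^d$ have entry $b$ at $v$ and $0$ elsewhere. Let $A\subseteq \cM_1$, $B\subseteq \cM_2$ and $F\subseteq \Gamma$ be nonempty finite sets with $0\in B$. For $\sigma: \Gamma\rightarrow \Sym(d)$ put
$$R(B, F, \sigma)=\Big\{\sum_{v\in [d],\ s\in F}\big(\delta_vb_{v, s}-\delta_{\sigma_s(v)}sb_{v, s}\big): b_{v, s}\in B\Big\}.$$
Denote by $N(A, B, F, \sigma)$ the largest cardinality of a subset of $A^d$ in which no two distinct elements have their difference in $R(B, F, \sigma)$.

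\begin{definition} \label{D-algebraic}
The \emph{algebraic entropy of $\cM_1$ relative to $\cM_2$} is
$$\halg(\cM_1|\cM_2):=\sup_A\inf_{B, F}\lim_{i\to \omega}\frac{1}{d_i}\log N(A, B, F, \sigma_i).$$
\end{definition}

If $\cM_2$ is a torsion abelian group, we may take $A$ and $B$ to be subgroups. Then $N(A, B, F, \sigma)$ is the order of the image of $A^d$ in $\cM_2^d/R(B, F, \sigma)$, and we recover the mean length of \cite{LL19} for the length function $\log|\cdot|$. In general $R(B, F, \sigma)$ is only a finite set.

\begin{theorem} \label{T-Peters}
For all countable $\Zb\Gamma$-modules $\cM_1\subseteq \cM_2$, one has
$$h(\cM_1|\cM_2)=\halg(\cM_1|\cM_2).$$
In particular, $\halg$ satisfies the addition formula of Corollary~\ref{C-module}.
\end{theorem}

We deduce this from a duality statement in which $\Gamma$ plays no role. The use of positive definite functions to pass between a group and its dual goes back to \cite{Peters}.

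For $t\in \Tb$, let $|t|$ be its distance to $0$. A \emph{datum} consists of a countable abelian group $G$, nonempty finite sets $I$ and $J$, and homomorphisms $\alpha: \Zb^I\rightarrow G$ and $\gamma: \Zb^J\rightarrow G$. For $x\in \widehat{G}$ put
$$|x|_\alpha=\frac{1}{|I|}\sum_{i\in I}|x(\alpha(e_i))|, \qquad |x|_\gamma=\frac{1}{|J|}\sum_{j\in J}|x(\gamma(e_j))|,$$
where $e_i$ and $e_j$ are the standard basis vectors. Put $Q_k=\{-k, \dots, k\}$. Let $T(\eps, \tau)$ be the largest cardinality of a subset of $\{x: |x|_\gamma\le \tau\}$ whose distinct elements satisfy $|x-y|_\alpha>\eps$. Let $P(k, l)$ be the largest cardinality of a subset of $\alpha(Q_k^I)$ in which no two distinct elements have their difference in $\gamma(Q_l^J)$.

\begin{lemma} \label{L-duality}
The following hold, with all choices independent of the datum.
\begin{enumerate}
\item For every $\eps>0$ there is a $k\in \Nb$ such that, for all $l\in \Nb$ and $\beta>0$, there is a $\tau>0$ with $T(\eps, \tau)\le 2e^{\beta|J|}P(k, l)$.
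\item For all $k\in \Nb$ and $\beta>0$ there is an $\eps>0$ such that, for every $\tau>0$, there is an $l\in \Nb$ with $P(k, l)\le 2e^{\beta|I|}T(\eps, \tau)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For a probability measure $\mu$ on $G$ put $\hat{\mu}(x)=\sum_g\mu(g)e^{2\pi \sqrt{-1}x(g)}$. Integrals are taken with respect to the Haar probability measure of $\widehat{G}$. Thus $\int \hat{\mu}=\mu(0)$, and if $\hat{\mu}\ge 0$ then $\mu(g)\le \mu(0)$ for all $g$.

We use two families of symmetric probability measures on $\Zb$. Let $p_k$ be the law of the difference of two independent binomial variables with parameters $k$ and $1/2$. It is supported on $Q_k$, and
\begin{align} \label{E-binomial}
p_k(0)\ge \frac{1}{k+1}, \qquad 0\le \hat{p}_k(t)=\cos^{2k}(\pi t)\le e^{-4k|t|^2}.
\end{align}
For $r>0$, let $q_r(n)$ be proportional to $e^{-r|n|}$. Then $\hat{q}_r$ is a multiple of a Poisson kernel, so it is smooth and strictly positive. Hence there is a $C_r>0$ with
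\begin{align} \label{E-geometric}
q_r(n+n')\ge e^{-r|n'|}q_r(n), \qquad \hat{q}_r(t+t')\ge e^{-C_r|t'|}\hat{q}_r(t).
\end{align}

(1). Take $k$ with $(k+1)e^{-k\eps^2}\le 1/2$. Given $l$ and $\beta$, put $r=\beta/(2l)$ and $\tau=\beta/(2C_r)$. Set
$$\mu=\alpha_*(p_k^{\otimes I}), \qquad \nu=\gamma_*(q_r^{\otimes J}), \qquad \lambda=(\mu*\nu)(0)=\int \hat{\mu}\hat{\nu}.$$
Let $U=\{x: |x|_\alpha\le \eps/2\}$. By \eqref{E-binomial} and the Cauchy-Schwarz inequality, outside $U$ we have $\hat{\mu}\le e^{-k\eps^2|I|}\le \mu(0)/2$. Since $\lambda\ge \mu(0)\nu(0)$, it follows that
$$\int_U\hat{\nu}\ge \int_U\hat{\mu}\hat{\nu}\ge \lambda-\mu(0)\nu(0)/2\ge \lambda/2.$$
The translates of $U$ by the points of a set realizing $T(\eps, \tau)$ are disjoint. For each such point $x$, \eqref{E-geometric} gives $\hat{\nu}(x+y)\ge e^{-\beta|J|/2}\hat{\nu}(y)$ for all $y$. Therefore
\begin{align} \label{E-duality1}
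\nu(0)=\int \hat{\nu}\ge T(\eps, \tau)e^{-\beta|J|/2}\lambda/2.
\end{align}

Next, the symmetric set $S=\gamma(Q_l^J)$ contains $0$, so by maximality $\alpha(Q_k^I)$ is covered by $P(k, l)$ translates of $S$. Thus $\mu(g+S)\ge 1/P(k, l)$ for some $g\in G$. By \eqref{E-geometric}, $\nu\ge e^{-\beta|J|/2}\nu(0)$ on $S$. As $\mu*\nu$ has nonnegative Fourier transform,
$$\lambda\ge (\mu*\nu)(g)\ge e^{-\beta|J|/2}\nu(0)/P(k, l).$$
Together with \eqref{E-duality1} this proves (1).

(2). Put $r=\beta/(2k)$ and $\eps=\beta/(2C_r)$. Given $\tau$, take $m$ with $(m+1)e^{-4m\tau^2}\le 1/2$, and put $l=2m$. This time set
$$\mu=\alpha_*(q_r^{\otimes I}), \qquad \nu=\gamma_*(p_m^{\otimes J}), \qquad \lambda=(\mu*\nu)(0).$$
Let $V=\{x: |x|_\gamma\le \tau\}$. Outside $V$ we have $\hat{\nu}\le e^{-4m\tau^2|J|}\le \nu(0)/2$, and so $\int_V\hat{\nu}\ge \nu(0)/2$. The set $V$ is covered by $T(\eps, \tau)$ translates of $U'=\{y: |y|_\alpha\le \eps\}$. Hence for some $x$ the integral of $\hat{\nu}$ over $x+U'$ is at least $\nu(0)/(2T(\eps, \tau))$. By \eqref{E-geometric}, $\hat{\mu}\ge e^{-\beta|I|/2}$ on $U'$. Therefore
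\begin{align} \label{E-duality2}
\lambda\ge \Big|\sum_g\mu(g)\nu(-g)e^{-2\pi\sqrt{-1}x(g)}\Big|=\int \hat{\mu}(y-x)\hat{\nu}(y)\, dy\ge \frac{e^{-\beta|I|/2}\nu(0)}{2T(\eps, \tau)}.
\end{align}

Let $E\subseteq \alpha(Q_k^I)$ realize $P(k, l)$. By \eqref{E-geometric}, $(\mu*\nu)(z)\ge e^{-\beta|I|/2}\lambda$ for every $z\in E$. Since $\nu$ is supported on $\gamma(Q_m^J)$ and $l=2m$, for each $g\in G$ there is at most one $z\in E$ with $\nu(z-g)\neq 0$. Thus
$$P(k, l)e^{-\beta|I|/2}\lambda\le \sum_g\mu(g)\sum_{z\in E}\nu(z-g)\le \nu(0).$$
Together with \eqref{E-duality2} this proves (2).
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T-Peters}]
Put $X=\widehat{\cM_2}$. Given $A$, $B$, $F$ and $\sigma$, consider the datum with $G=\cM_2^d$, $I=[d]\times A$, $J=[d]\times F\times B$, and
$$\alpha(e_{v, a})=\delta_va, \qquad \gamma(e_{v, s, b})=\delta_vb-\delta_{\sigma_s(v)}sb.$$
We write $T_i$ and $P_i$ for the resulting numbers when $\sigma=\sigma_i$.

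For a nonempty finite set $D\subseteq \cM_2$, define a pseudometric on $X$ by $\rho_D(x, y)=\frac{1}{|D|}\sum_{m\in D}|x(m)-y(m)|$. Under the identification $\widehat{G}=X^d$ we have
$$|\varphi-\psi|_\alpha=\bar{\rho}_A(\varphi, \psi), \qquad |\varphi|_\gamma=\frac{1}{|F|}\sum_{s\in F}\bar{\rho}_{sB}(s\varphi, \varphi\sigma_s).$$
As $D$ exhausts $\cM_2$, the pseudometrics $|D|\rho_D$ increase and separate the points of $X$. So by Lemma~\ref{L-average} the sets $\{\varphi: |\varphi|_\gamma\le \tau\}$, indexed by $(B, F, \tau)$, and the sets $\Map(X, F, \delta, \sigma)$, indexed by $(F, \delta)$, are mutually cofinal, uniformly in $\sigma$. Also $h(\cM_1|\cM_2)=\sup_Ah(X, \rho_A)$ by Lemma~\ref{L-pseudometric}(1). Hence
\begin{align} \label{E-top}
h(\cM_1|\cM_2)=\sup_{A, \eps}\inf_{B, F, \tau}\lim_{i\to \omega}\frac{1}{d_i}\log T_i(\eps, \tau).
\end{align}

Put $A_k=\{\sum_{a\in A}n_aa: n_a\in Q_k\}$, and define $B_l$ in the same way. Then $P_i(k, l)=N(A_k, B_l, F, \sigma_i)$. Since $A\subseteq A_k$ and $B\subseteq B_l$, and $N$ is increasing in $A$ and decreasing in $B$, we have
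\begin{align} \label{E-alg}
\halg(\cM_1|\cM_2)=\sup_{A, k}\inf_{B, F, l}\lim_{i\to \omega}\frac{1}{d_i}\log P_i(k, l).
\end{align}

Given $A$ and $\eps$, take $k$ from Lemma~\ref{L-duality}(1). For all $B$, $F$, $l$ and $\beta$, the infimum in \eqref{E-top} is at most $\beta|F||B|+\lim_{i\to \omega}\frac{1}{d_i}\log P_i(k, l)$. Letting $\beta\to 0$, and then taking the infimum over $(B, F, l)$, we get $h(\cM_1|\cM_2)\le \halg(\cM_1|\cM_2)$.

Given $A$, $k$ and $\beta$, take $\eps$ from Lemma~\ref{L-duality}(2). Then the infimum in \eqref{E-alg} is at most $\beta|A|+h(\cM_1|\cM_2)$. Letting $\beta\to 0$ gives the reverse inequality.
\end{proof}

\section{Determinants} \label{S-determinant}

In this section $\Gamma$ is any countable group, and $R=\Zb\Gamma$. For $A\in M_{n, m}(R)$ we write $\coker(A)=R^m/R^nA$.

A matrix $A\in M_n(R)$ is \emph{nonsingular} if it is injective on $\ell^2(\Gamma)^n$, that is, if its von Neumann rank is $n$. Its Fuglede-Kadison determinant is
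$$\det(A)=\exp\int_0^\infty \log t\, d\mu(t)\in \Rb_{\ge 0},$$
where $\mu$ is the spectral measure of $|A|$, of total mass $n$. A product of square matrices is nonsingular exactly when each factor is. On nonsingular matrices $\det$ is multiplicative. A block triangular matrix with nonsingular diagonal blocks is nonsingular, and its determinant is the product of theirs \cite[Theorem 3.14]{Luck02}.

A finitely presented module $\coker(A)$, with $A\in M_{n, m}(R)$, has \emph{rank zero} if $A$ has von Neumann rank $m$. This does not depend on the presentation. Such a module is a quotient of $\coker(A^*A)$, and $A^*A$ is nonsingular.

\begin{definition} \label{D-function}
An \emph{entropy function} for $\Gamma$ is an $\Rb_{\ge 0}$-valued function $h$ on the isomorphism classes of finitely presented $R$-modules of rank zero, such that
\begin{enumerate}
\item $h(\coker(A))=\log\det(A)$ for every nonsingular $A$,
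\item $h(\cM_1\oplus \cM_2)=h(\cM_1)+h(\cM_2)$,
\item $h(\cM_3)\le h(\cM_2)\le h(\cM_1)+h(\cM_3)$ for every exact sequence $\cM_1\rightarrow \cM_2\rightarrow \cM_3\rightarrow 0$ of such modules.
\end{enumerate}
\end{definition}

Conditions (2) and (3) are those of a Sylvester module rank function \cite[Definition 2.1]{Li21}.

\begin{proposition} \label{P-sofic}
If $\Gamma$ is sofic, then the entropy of Section~\ref{S-entropy} is an entropy function.
\end{proposition}
\begin{proof}
Hayes proved that for nonsingular $A$ the action on the dual of $\coker(A)$ has topological entropy $\log\det(A)$, for every sofic approximation \cite[Theorem 1.1]{Hayes16}. By Remark~\ref{R-comparison} this gives (1). For (3), let $\cN$ be the image of $\cM_1$ in $\cM_2$. By Corollary~\ref{C-module} we have $h(\cM_2)=h(\cN|\cM_2)+h(\cM_3)$, and $0\le h(\cN|\cM_2)\le h(\cN)\le h(\cM_1)$. In particular $h$ is finite on finitely presented modules of rank zero. Finally, the map $\varphi\mapsto (\varphi, 0)$ shows that $h(\cM_1|\cM_1\oplus \cM_2)=h(\cM_1)$. Thus (2) also follows from Corollary~\ref{C-module}.
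\end{proof}

\begin{theorem} \label{T-determinant}
For a countable group $\Gamma$, the following are equivalent:
\begin{enumerate}
\item $\Gamma$ has an entropy function.
\item $\det(A)\ge 1$ for every nonsingular matrix $A$ over $\Zb\Gamma$.
\end{enumerate}
\end{theorem}

Condition (2) is the determinant conjecture \cite[Conjecture 13.2]{Luck02} for nonsingular matrices. Clearly (1) implies (2). From now until the end of the proof we assume (2). The letters $\cM$, $\cN$ and $\cW$ stand for finitely presented modules of rank zero. Put
$$u_0(\cM)=\inf\{\log\det(B): B \mbox{ is nonsingular and } \cM \mbox{ is a quotient of } \coker(B)\}.$$
This is finite and nonnegative, and it is subadditive for direct sums. So the same is true of
$$u(\cM):=\lim_{k\to \infty}\frac{1}{k}u_0(\cM^k).$$

The next lemma is Schanuel's argument, with the determinant recorded.

\begin{lemma} \label{L-Schanuel}
Let $D\in M_{n, m}(R)$, and let $B\in M_r(R)$ be nonsingular. Suppose that $\coker(D)$ is a quotient of $\coker(B)$. Then there is a matrix $Y$ over $R$ such that $Y\diag(D, I_r)$ is a nonsingular matrix with determinant $\det(B)$.
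\end{lemma}
\begin{proof}
Let $\pi: R^r\rightarrow \coker(D)$ and $\pi': R^m\rightarrow \coker(D)$ be the two surjections, written on the right. Choose matrices $P$ and $Q$ with $P\pi'=\pi$ and $Q\pi=\pi'$. Consider the automorphisms
$$U_1: (x, y)\mapsto (x, y-xQ), \qquad U_2: (x, y)\mapsto (x+yP, y)$$
of $R^m\oplus R^r$. The first sends $R^m\oplus \ker(\pi)$ into the kernel of $(x, y)\mapsto x\pi'+y\pi$. The second sends this kernel into $\ker(\pi')\oplus R^r$. Hence the rows of $\diag(I_m, B)U_1U_2$ are left linear combinations of the rows of $\diag(D, I_r)$. Both $U_1$ and $U_2$ have determinant $1$.
\end{proof}

\begin{lemma} \label{L-principal}
For every nonsingular $A$, one has $u(\coker(A))=\log\det(A)$.
\end{lemma}
\begin{proof}
When $D=A$, the matrix $Y$ of Lemma~\ref{L-Schanuel} is square and nonsingular. Thus $\det(B)=\det(Y)\det(A)\ge \det(A)$, and so $u_0(\coker(A))=\log\det(A)$. Apply this to $\diag(A, \dots, A)$.
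\end{proof}

The main step is that an extension costs no more than the corresponding direct sum. We prove it with a block Toeplitz matrix. Similar truncations are used to extend Sylvester rank functions to polynomial rings \cite{JZ19}.

\begin{lemma} \label{L-extension}
For every exact sequence $\cM_1\rightarrow \cM_2\rightarrow \cM_3\rightarrow 0$, one has $u(\cM_2)\le u(\cM_1\oplus \cM_3)$.
\end{lemma}
\begin{proof}
Write $\cM_j=\coker(A_j)$ for $j=1, 3$. The module $\cM_2$ is generated by the images of the generators of $\cM_1$ and by lifts of the generators of $\cM_3$. Thus it is a quotient of $\coker(D+E)$, where
$$D=\begin{bmatrix} A_1 & 0\\ 0 & A_3\end{bmatrix}, \qquad E=\begin{bmatrix} 0 & 0\\ C & 0\end{bmatrix}$$
for some matrix $C$.

Suppose that $\cM_1\oplus \cM_3$ is a quotient of $\coker(B)$ with $B\in M_r(R)$ nonsingular. Take $Y$ from Lemma~\ref{L-Schanuel}, and put $D'=\diag(D, I_r)$ and $E'=\diag(E, 0_r)$. Consider the $k\times k$ block matrix
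$$Z=\begin{bmatrix} D' & E' & & \\ & D' & \ddots & \\ & & \ddots & E'\\ & & & D'\end{bmatrix}.$$
The matrix $\diag(Y, \dots, Y)Z$ is block triangular with diagonal blocks $YD'$. So it is nonsingular with determinant $\det(B)^k$, and its cokernel maps onto $\coker(Z)$.

After removing the generators killed by the blocks $I_r$, the module $\coker(Z)$ has columns of generators $x_j, y_j$ for $1\le j\le k$, with relations
$$A_1x_j=0 \quad (j\le k), \qquad Cx_{j+1}+A_3y_j=0 \quad (j<k), \qquad A_3y_k=0.$$
Grouping $x_{j+1}$ with $y_j$, we see that
$$\coker(Z)\cong \cM_1\oplus \coker(D+E)^{k-1}\oplus \cM_3.$$
Hence $u_0(\cM_2^{k-1})\le k\log\det(B)$. Letting $k\to \infty$ and taking the infimum over $B$, we get $u(\cM_2)\le u_0(\cM_1\oplus \cM_3)$. Now apply this to the direct sum of $n$ copies of the given sequence, divide by $n$, and let $n\to \infty$.
\end{proof}

The rest is a separation argument of the kind used by Goodearl and Handelman to construct rank functions \cite{GH}; see also \cite{HL}.

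\begin{proof}[Proof of Theorem~\ref{T-determinant}]
Let $\preceq$ be the smallest preorder on isomorphism classes such that $\cM_3\preceq \cM_2$ whenever $\cM_3$ is a quotient of $\cM_2$, and $\cM_2\preceq \cM_1\oplus \cM_3$ for every exact sequence $\cM_1\rightarrow \cM_2\rightarrow \cM_3\rightarrow 0$. Both kinds of relation persist when the same summand is added to each side. Hence $\preceq$ is compatible with direct sums. The function $u$ is increasing for $\preceq$, by its definition and Lemma~\ref{L-extension}.

Definition~\ref{D-function} is a system of linear inequalities in the unknowns $h(\cM)$, with integer coefficients and real constant terms. Each unknown is confined to a bounded interval by finitely many of them. Indeed, if $\cM$ is a quotient of $\coker(B)$ with $B$ nonsingular, we include in the system the inequality $h(\cM)\le h(\coker(B))$, which is again of the form $h(\cM)\le h(\cN)$ with $\cM\preceq \cN$.

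Suppose that the system has no solution. By compactness, some finite subsystem has none. By Farkas' lemma, some nonnegative combination of its inequalities cancels all the unknowns and leaves a false inequality between constants. The combinations which cancel the unknowns form a rational polyhedral cone, so we may take one with integer coefficients.

Collect the modules occurring in this combination into direct sums. We obtain $\cM\preceq \cN$ and nonsingular matrices $A$ and $B$ such that $\det(A)>\det(B)$ and
$$[\cN]-[\cM]+[\coker(A)]-[\coker(B)]=0$$
in the Grothendieck group for direct sums. Thus
$$\coker(A)\oplus \cN\oplus \cW'\cong \coker(B)\oplus \cM\oplus \cW'$$
for some $\cW'$. With $\cW=\cN\oplus \cW'$ we get $\coker(A)\oplus \cW\preceq \coker(B)\oplus \cW$. By induction,
$$\coker(A)^k\preceq \coker(A)^k\oplus \cW\preceq \coker(B)^k\oplus \cW$$
for all $k\in \Nb$. Applying $u$ and Lemma~\ref{L-principal}, we obtain
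$$k\log\det(A)\le k\log\det(B)+u(\cW).$$
This is false for large $k$.
\end{proof}

\begin{corollary} \label{C-rank}
Suppose that $\Gamma$ satisfies the conditions of Theorem~\ref{T-determinant}. Then there are Sylvester matrix rank functions $\rk_p$ for $\Fb_p\Gamma$, one for each prime $p$, such that
$$\sum_p(n-\rk_p(A))\log p\le \log\det(A)$$
for every nonsingular $A\in M_n(\Zb\Gamma)$.
\end{corollary}
\begin{proof}
Let $h$ be an entropy function. Every finitely presented $\Fb_p\Gamma$-module is a finitely presented $R$-module of rank zero, and $h(\Fb_p\Gamma)=\log\det(p)=\log p$. So $h/\log p$ is a Sylvester module rank function for $\Fb_p\Gamma$. Let $\rk_p$ be the corresponding matrix rank function \cite[Theorem 2.4]{Li21}. Put $\cM=\coker(A)$, and let $m$ be a product of distinct primes. The exact sequence $\cM\overset{m}{\rightarrow}\cM\rightarrow \bigoplus_{p|m}\cM/p\cM\rightarrow 0$ gives $\sum_{p|m}h(\cM/p\cM)\le h(\cM)$.
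\end{proof}

Recall that a Sylvester rank function is \emph{faithful} if every nonzero element has positive rank. A ring with such a function is stably finite \cite{AOP}.

\begin{corollary} \label{C-faithful}
Let $p$ and $q$ be distinct primes. If the wreath product $W=(\Zb/q\Zb)\wr \Gamma$ has an entropy function, then $\Fb_p\Gamma$ has a faithful Sylvester rank function.
\end{corollary}
\begin{proof}
Let $h$ be an entropy function for $W$, and define $\rk_p$ on $\Fb_pW$ as above. Let $0\neq a\in \Fb_p\Gamma$. Multiplying by a unit, we may assume that the identity element $1\in \Gamma$ has coefficient $1$ in $a$. Let $S$ be the rest of the support of $a$. For $s\in \Gamma$, let $e_s\in \Zb[1/q]W$ be the average over the copy of $\Zb/q\Zb$ at $s$. Then
$$e=(1-e_1)\prod_{s\in S}e_s$$
is a projection of trace $t=(1-q^{-1})q^{-|S|}$. For $s\in S$, the element $ses^{-1}$ has the factor $1-e_s$, so $ese=0$. Thus $eae=e$ in $\Fb_pW$, and $\rk_p(a)\ge \rk_p(e)$.

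Take $j\in \Nb$ with $p^j\equiv 1 \pmod{q^{|S|+1}}$. The elements $f=1+(p^j-1)e$ and $f'=1+(p^j-1)(1-e)$ lie in $\Zb W$, and $f'f=p^j$ and $\det(f)=p^{jt}$. So $\cM=\coker(f)$ is killed by $p^j$, and $\cM/p\cM\cong (\Fb_pW)e$. The exact sequences
$$\cM/p\cM\overset{p^i}{\longrightarrow}\cM/p^{i+1}\cM\longrightarrow \cM/p^i\cM\longrightarrow 0$$
give $jt\log p=h(\cM)\le jh(\cM/p\cM)=j\,\rk_p(e)\log p$. Therefore $\rk_p(a)\ge t>0$.
\end{proof}

There is a group $\Gamma$ for which $\Fb_2\Gamma$ is not directly finite \cite{OpenAI}. By Corollary~\ref{C-faithful}, the group $(\Zb/3\Zb)\wr \Gamma$ has no entropy function. Thus the condition in Theorem~\ref{T-determinant} is a real restriction.

\end{document}
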